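\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{condition}{Condition}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\tp}{\widetilde{p}}

\begin{document}

\title{Random walks on graphs without volume and time doubling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a two-sided transition probability estimate, with matching exponents and absolute constants, for the random walk on an arbitrary weighted graph. Both of its terms are defined by the Dirichlet form. It follows that the normalized heat kernels of any two roughly isometric graphs with controlled weights are bounded by powers of each other, on and off the diagonal. In continuous time, changing the weights by a factor of at most $\Lambda$ changes the logarithm of the normalized heat kernel by a factor of at most $\Lambda$, and this is sharp.

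MSC2020 60J10, 60J45, 31C20, 35K08
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\Gamma$ be a countably infinite connected graph, possibly with loops. Its edges carry symmetric weights $\mu_{x,y}>0$ with $\mu(x)=\sum_y\mu_{x,y}<\infty$. The random walk $X_n$ has transition matrix $P(x,y)=\mu_{x,y}/\mu(x)$, and we put
\[
p_n(x,y)=\frac{\bP_x(X_n=y)}{\mu(y)},\qquad \tp_n=p_n+p_{n+1}.
\]
We write $d(x,y)$ for the graph distance, $B(x,R)$ for the open ball and $V(x,R)$ for its measure. The sign $\simeq$ denotes equality up to bounded factors.

On $\Z^d$ and on many fractal graphs $V(x,R)\simeq R^\alpha$, and for $n\ge\max\{1,d(x,y)\}$
\begin{equation}\label{SG}
\frac{c}{n^{\alpha/\beta}}\,e^{-C(d(x,y)^\beta/n)^{1/(\beta-1)}}
\le\tp_n(x,y)\le
\frac{C}{n^{\alpha/\beta}}\,e^{-c(d(x,y)^\beta/n)^{1/(\beta-1)}}.
\end{equation}
Estimates of this type were characterized by Delmotte \cite{De} for $\beta=2$ and by Grigor'yan and Telcs \cite{GT} in general. Telcs \cite{Te} replaced $R^\beta$ by a doubling mean exit time. In his upper estimate the exit time may depend on the center of the ball. His two-sided estimate requires it to be uniform in space, together with volume doubling and the elliptic Harnack inequality. The stability of \eqref{SG} under bounded changes of the weights and under rough isometries was proved in \cite{BB,HK}.

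Each of these results starts from a given estimate and describes the graphs that satisfy it. We ask instead the following.

\begin{quote}
Is there a two-sided estimate which holds on every graph? How much of the heat kernel survives a rough isometry if no doubling property and no Harnack inequality is available?
\end{quote}

One might expect very little. The Liouville property is unstable \cite{Ly,Be}, and so is the polynomial rate of decay of $p_n(x,x)$ at a given vertex (Section \ref{s:unstable}). Nevertheless both questions have general answers. To state them we need substitutes for the volume and for the kernel function of \cite{Te}. Let
\[
\|f\|^2=\sum_xf(x)^2\mu(x),\qquad
\cE(f)=\frac12\sum_{x,y}\mu_{x,y}(f(x)-f(y))^2,\qquad
\cE_\theta(f)=\cE(f)+\theta\|f\|^2 .
\]
For a nonempty set $D$, finite or not, $\lambda(D)$ is the infimum of $\cE(f)/\|f\|^2$ over the nonzero $f\in\ell^2(\mu)$ supported in $D$.

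\begin{definition}
The effective volume at $x$ and time $n\ge1$ is
\begin{equation}\label{W}
W(x,n)=\inf\{n\cE(f)+\|f\|^2:f(x)=1\}.
\end{equation}
We write $W_n(x,y)=\sqrt{W(x,n)W(y,n)}$.
\end{definition}

\begin{definition}
A function $\psi:\Gamma\to\mathbb R$ is $\theta$-admissible if for all finitely supported $f\ge0$
\begin{equation}\label{adm}
Q_\psi(f):=\sum_{x,y}\mu_{x,y}\big[\cosh(\psi(x)-\psi(y))-1\big]f(x)f(y)\le\cE_\theta(f).
\end{equation}
\end{definition}

\begin{definition}\label{d:k}
The kernel function $k(n,x,y)$ is the supremum of the numbers $k\in(0,n]$ for which there is a $(k/n)$-admissible $\psi$ with $\psi(x)=0$ such that the set $D=\{\psi<k\}$ satisfies
\begin{equation}\label{alt}
y\notin D\qquad\text{or}\qquad\lambda(D)\ge k/n .
\end{equation}
If there is no such number, $k(n,x,y)=0$.
\end{definition}

The two cases in \eqref{alt} are two reasons for the walk to leave $D$: its target lies outside, or $D$ cannot hold it for $n$ steps.

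\begin{condition}
The graph has controlled weights, $(\mathbf p_0)$, if for some $p_0>0$
\begin{equation}\label{p0}
P(x,y)\ge p_0\qquad\text{whenever }x\sim y .
\end{equation}
\end{condition}

\begin{theorem}\label{t:main}
There are absolute constants $c,C>0$ such that on every weighted graph, for all $x,y\in\Gamma$ and $n\ge1$,
\begin{equation}\label{UE}
\tp_n(x,y)\le\frac{C}{W_n(x,y)}\exp\big(-c\,k(n,x,y)\big),
\end{equation}
and, provided that $1+k(n,x,y)\le cn$,
\begin{equation}\label{LE}
\tp_n(x,y)\ge\frac{c}{W_n(x,y)}\exp\big(-C\,k(n,x,y)\big).
\end{equation}
Under $(p_0)$, \eqref{LE} holds for all $n\ge\max\{1,d(x,y)\}$, with constants depending only on $p_0$.
\end{theorem}

The graph need not be locally finite, so the theorem covers every irreducible reversible Markov chain on $\Gamma$. The proviso excludes only a range where the kernel is exponentially small in $n$ and may vanish.

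For a graph which satisfies \eqref{SG} with $\alpha<\beta$, the estimates \eqref{UE} and \eqref{LE} are the same as \eqref{SG}. If $\alpha>\beta$, then $k$ contains a term $\log n$, so the polynomial factor is determined only up to a power. In this generality that cannot be avoided by any formula which is stable under changes of the weights. These points are explained in Section \ref{s:ex}.

\begin{definition}
A map $\Phi:\Gamma\to\Gamma'$ between weighted graphs is a rough isometry if, for some $a,b\ge1$, every vertex of $\Gamma'$ is within distance $b$ of $\Phi(\Gamma)$ and
\begin{equation}\label{RI}
a^{-1}d(x,y)-b\le d'(\Phi x,\Phi y)\le a\,d(x,y)+b,\qquad
a^{-1}\le\frac{\mu'(\Phi x)}{\mu(x)}\le a .
\end{equation}
\end{definition}

Let $\tau_y=\min\{j\ge0:X_j=y\}$, and let
\[
d_G(x,y)=-\tfrac12\log\big(\bP_x(\tau_y<\infty)\,\bP_y(\tau_x<\infty)\big)
\]
be the symmetrized Green distance (cf.\ \cite{BlB}).

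\begin{theorem}\label{t:RI}
Let $\Phi:\Gamma\to\Gamma'$ be a rough isometry between graphs satisfying $(p_0)$, and let $x'=\Phi x$, $y'=\Phi y$. Then the following hold, with constants depending only on $a,b,p_0$.
\begin{enumerate}
\item $W'(x',n)\simeq W(x,n)$ and $1+k'(n,x',y')\simeq1+k(n,x,y)$.
\item Let $r_n(x,y)$ denote either $W_n(x,y)\tp_n(x,y)$ or $\sqrt{\mu(x)\mu(y)}\,\tp_n(x,y)$, with the same choice on $\Gamma'$. For $n\ge\max\{1,d(x,y),d'(x',y')\}$,
\begin{equation}\label{holder}
c\,r_n(x,y)^C\le r'_n(x',y')\le C\,r_n(x,y)^c .
\end{equation}
\item $1+d'_G(x',y')\simeq1+d_G(x,y)$.
\end{enumerate}
\end{theorem}

Thus, on the logarithmic scale, the whole heat kernel is a rough isometry invariant. In particular, on a finitely generated group it does not depend on the symmetric, finitely supported, generating step distribution.

For continuous time and a fixed reference measure, no unspecified constants are needed. Let $m$ be any positive function on $\Gamma$. Let $H_t$ be the minimal heat semigroup on $\ell^2(m)$ generated by
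\[
Lf(x)=\frac1{m(x)}\sum_y\mu_{x,y}(f(y)-f(x)),
\]
and let $h_t(x,y)$ be its kernel with respect to $m$. For $A,B\subset\Gamma$ put
\[
N_t(A,B)=\|1_BH_t1_A\|_{\ell^2(m)\to\ell^2(m)} .
\]
For single vertices $N_t(\{x\},\{y\})=\sqrt{m(x)m(y)}\,h_t(x,y)$.

\begin{theorem}\label{t:exact}
Let $\mu,\mu'$ be weights on the same graph, let $m$ be the same for both, and let $\Lambda\ge1$, $t>0$ and $A,B\subset\Gamma$.
\begin{enumerate}
\item If $\Lambda^{-1}\le\mu'_e/\mu_e\le\Lambda$ on every edge $e$, then
\begin{equation}\label{exact}
N_t(A,B)^{\Lambda}\le N'_t(A,B)\le N_t(A,B)^{1/\Lambda}.
\end{equation}
\item If $\mu'_e=\omega_e\mu_e$, where the $\omega_e>0$ are arbitrarily dependent random variables with $\bE\,\omega_e\le\Lambda$ and $\bE\max\{1,\omega_e^{-1}\}\le\Lambda$, then
\[
\bE\log N'_t(A,B)\ge\Lambda\log N_t(A,B).
\]
\end{enumerate}
\end{theorem}

Both exponents in \eqref{exact} are optimal. Since the sets are arbitrary, \eqref{exact} also controls polynomial factors when the graph is regular. In Section \ref{s:regular} we use it to obtain a short quantitative form of the Barlow--Bass stability theorem.

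Let us compare this with earlier work. Within the doubling theory, stable characterizations of heat kernel estimates were given in \cite{BB,BCK,AB}, and the elliptic Harnack inequality was shown to be stable in \cite{BM}. Recently Eriksson-Bique \cite{EB} proved the resistance conjecture, which replaces the cutoff Sobolev inequality by a capacity bound in the two-sided case. For the upper estimate alone, see the counterexample in \cite{GSYZ}. Outside that theory, Nash inequalities control $\sup_xp_n(x,x)$ \cite{CKS}, and Pittet and Saloff-Coste \cite{PS} proved the stability of the return probability on groups. The Carne--Varopoulos bound \cite{Ca} holds on all graphs, but has no matching lower bound. To our knowledge, neither a two-sided estimate nor a pointwise comparison such as \eqref{holder} was known for arbitrary graphs.

Several of our tools are classical. Exponential weights go back to Agmon \cite{Ag} and Davies \cite{Da}; for the time-dependent version see \cite{Gr}. They were combined with the cutoff Sobolev inequality in \cite{AB,MS}. Lemma \ref{l:ratio} is a form of the supersolution construction of Hardy weights \cite{DFP,KPP}. Norris \cite{No} obtained sharp variational estimates for uniformly elliptic operators in Euclidean space. The pair of forward and backward solutions in the proof of Theorem \ref{t:exact} is familiar from the Schr\"odinger problem \cite{Le}. The special case $N_{\Lambda t}\ge N_t^\Lambda$ of \eqref{exact} is a continuous-time relative of the Blakley--Dixon inequality, proved by Sa\u{g}lam \cite{Sa}. The point of the present paper is that exponential weights lose nothing: the ratio of two suitable supersolutions always gives a weight of the right size, and \eqref{adm} is stable.

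Section \ref{s:pre} contains the preliminaries. Theorem \ref{t:main} is proved in Section \ref{s:gen}, and Theorems \ref{t:RI} and \ref{t:exact} in Section \ref{s:stab}. Section \ref{s:ex} gives examples.

\section{Basic definitions and preliminaries}\label{s:pre}

In this section and the next, $c$ and $C$ denote absolute constants.

\subsection{The resolvent}

The operator $P$ is a self-adjoint contraction of $\ell^2(\mu)$, and $\cE(f)=\langle(I-P)f,f\rangle$. By the spectral theorem,
\begin{equation}\label{mono}
p_j(x,x)\le p_{2n}(x,x)\qquad\text{for }j\ge2n\ge0 .
\end{equation}
For nonempty $D\subset\Gamma$ let $P^D=1_DP1_D$. Let $p^D_j$ be the kernel of the killed walk, extended by zero. Since $P^D$ has nonnegative entries,
\begin{equation}\label{norm}
\|P^D\|=1-\lambda(D).
\end{equation}
We shall use the Schur test: if a symmetric operator $T$ has nonnegative entries and $Tv\le av$ for a positive function $v$, then $\|T\|\le a$.

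For $\theta>0$ the resolvent $G^D_\theta=(1+\theta-P^D)^{-1}$ on $\ell^2(D)$ has the kernel
\[
g^D_\theta(x,y)=\sum_{j\ge0}(1+\theta)^{-j-1}p^D_j(x,y).
\]
The superscript is omitted when $D=\Gamma$. We recall that
\[
\langle G^D_\theta u,u\rangle=\max\{2\langle u,f\rangle-\cE_\theta(f):f\in\ell^2(D)\}.
\]
Hence the kernel $g_\theta-g^D_\theta$ is positive semidefinite, and for $x\in D$
\begin{equation}\label{cap}
g^D_\theta(x,x)^{-1}=\min\{\cE_\theta(f):f\in\ell^2(D),\ f(x)=1\}.
\end{equation}
The function $v=g_\theta(\cdot,x)$ is positive and satisfies $Pv\le(1+\theta)v$ and $\cE_\theta(v,f)=f(x)$. The strong Markov property gives
\begin{equation}\label{hit}
\bE_x(1+\theta)^{-\tau_y}=g_\theta(x,y)/g_\theta(y,y).
\end{equation}

\subsection{The effective volume}

By definition $\mu(x)\le W(x,n)\le(n+1)\mu(x)$, and $W(x,n)\le(n/l)W(x,l)$ for $1\le l\le n$. From \eqref{cap},
\begin{equation}\label{gW}
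\frac1{\theta W(x,n)}\le g_\theta(x,x)\le\frac n{W(x,n)}\qquad\text{for }\theta\ge1/n .
\end{equation}

\begin{lemma}\label{l:diag}
For $j\ge n\ge4$ and every nonempty $D\subset\Gamma$,
\[
p^D_j(x,y)\le\frac{Ce^{-n\lambda(D)/2}}{W_n(x,y)},\qquad
|p_{j+2}(x,y)-p_j(x,y)|\le\frac{C}{nW_n(x,y)} .
\]
\end{lemma}

\begin{proof}
Let $l=\lfloor n/4\rfloor$, $v=p_l(x,\cdot)$ and $b=\|v\|^2=p_{2l}(x,x)>0$. The function $f=(I+P)P^lv$ has $f(x)\ge b$. By the spectral theorem,
\[
l\cE(f)+\|f\|^2\le b\max_{|\xi|\le1}\big(l(1-\xi)+1\big)(1+\xi)^2\xi^{2l}\le6b .
\]
Thus $W(x,l)\le6/b$, which gives $\|p_l(x,\cdot)\|^2\le C/W(x,n)$.

Now $p^D_j(x,y)=\langle p^D_l(x,\cdot),(P^D)^{j-2l}p^D_l(y,\cdot)\rangle$ and $j-2l\ge n/2$. The first bound follows from \eqref{norm}. The second follows in the same way from $|\xi|^{j-2l}(1-\xi^2)\le4/n$ on $[-1,1]$.
\end{proof}

\subsection{Admissible functions}

Put $\chi(s)=\cosh s-1$. Its power series shows that
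\begin{equation}\label{scale}
\chi(\varepsilon s)\le\varepsilon^2\chi(s),\qquad
Q_{\varepsilon\psi}(f)\le\varepsilon^2Q_\psi(f)\qquad(0\le\varepsilon\le1,\ f\ge0).
\end{equation}
Admissibility is preserved by truncating $\psi$ and by adding a constant. By monotone convergence on the left and continuity on the right, \eqref{adm} extends to all nonnegative $f\in\ell^2(\mu)$.

\begin{lemma}\label{l:ratio}
Let $u,v>0$ on $D$, with $P^Du$ and $P^Dv$ finite, and let $\psi=\frac12\log(u/v)$. For every $f\ge0$ with finite support in $D$,
\begin{equation}\label{ratio}
Q_\psi(f)\le\cE(f)+\frac12\sum_{z\in D}f(z)^2\Big(\frac{P^Du-u}{u}+\frac{P^Dv-v}{v}\Big)(z)\,\mu(z).
\end{equation}
In particular, if $Pu\le(1+\theta)u$ and $Pv\le(1+\theta)v$ on $\Gamma$, then $\psi$ is $\theta$-admissible.
\end{lemma}

\begin{proof}
With $\varphi=\sqrt{uv}$ we have the identity
\[
\cosh(\psi(z)-\psi(w))\frac{\varphi(w)}{\varphi(z)}=\frac12\Big(\frac{u(w)}{u(z)}+\frac{v(w)}{v(z)}\Big).
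\]
Also $2f(z)f(w)\le f(z)^2\varphi(w)/\varphi(z)+f(w)^2\varphi(z)/\varphi(w)$. By symmetry of the weights,
\[
\sum_{z,w}\mu_{z,w}\cosh(\psi(z)-\psi(w))f(z)f(w)
\le\frac12\sum_zf(z)^2\Big(\frac{P^Du}u+\frac{P^Dv}v\Big)(z)\,\mu(z).
\]
The left side equals $Q_\psi(f)+\|f\|^2-\cE(f)$.
\end{proof}

The next lemma shows that constants in Definition \ref{d:k} do not matter.

\begin{lemma}\label{l:scale}
Let $M\ge1$ and $0<k\le n$. Suppose that $\psi(x)=0$ and that $Q_\psi(f)\le M\cE_{k/n}(f)$ for all finitely supported $f\ge0$. Suppose also that $D=\{\psi<k/M\}$ satisfies $y\notin D$ or $\lambda(D)\ge k/(Mn)$. Then $k(n,x,y)\ge k/M^3$.
\end{lemma}

\begin{proof}
Put $k_1=k/M^3$ and $\psi_1=\psi/M^2$. By \eqref{scale}, $Q_{\psi_1}\le M^{-3}\cE_{k/n}\le\cE_{k_1/n}$. Moreover $\{\psi_1<k_1\}=D$, so \eqref{alt} holds for $k_1$.
\end{proof}

\begin{remark}\label{r:lip}
Assume $(p_0)$ and $\theta\le1$. Testing \eqref{adm} on the indicator of two neighbors $z,w$ gives $\chi(\psi(z)-\psi(w))\le2/p_0$. Hence $\theta$-admissible functions are Lipschitz, with a constant depending only on $p_0$.

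Since $f(z)^2+f(w)^2=2f(z)f(w)+(f(z)-f(w))^2$, condition \eqref{adm} is then equivalent, up to multiplying $\psi$ by a constant, to
\[
\sum_{z,w}\mu_{z,w}(\psi(z)-\psi(w))^2f(z)^2\le\cE_\theta(f).
\]
This is a cutoff Sobolev inequality of the kind used in \cite{AB}.
\end{remark}

\section{The general theory}\label{s:gen}

In this section we prove Theorem \ref{t:main}.

\subsection{The upper estimate}

We first bound the part of the resolvent that comes from paths leaving $D$.

\begin{lemma}\label{l:agmon}
Let $\theta,k>0$, let $\psi$ be $\theta$-admissible with $\psi(x)=0$, and put $D=\{\psi<k\}$ and $s=\theta/128$. Then for all $y$,
\[
g_s(x,y)-g^D_s(x,y)\le2e^{-k/16}\sqrt{g_s(x,x)g_s(y,y)} .
\]
\end{lemma}

\begin{proof}
Since $g_s-g_s^D$ is positive semidefinite, it is enough to show
\begin{equation}\label{agdiag}
g_s(x,x)-g_s^D(x,x)\le4e^{-k/8}g_s(x,x).
\end{equation}
This is trivial if $e^{k/16}<2$, so assume $e^{k/16}\ge2$. By truncation we may also assume $0\le\psi\le k$.

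Let $\gamma=1/g_s(x,x)$ and $h=\gamma g_s(\cdot,x)$. For bounded $\eta$ with $\eta(x)=1$, expanding the square on each edge gives
\begin{equation}\label{gst}
\cE_s(\eta h)=\cE_s(h,\eta^2h)+\mathcal D(\eta)=\gamma+\mathcal D(\eta),
\end{equation}
where
\[
\mathcal D(\eta)=\frac12\sum_{z,w}\mu_{z,w}h(z)h(w)(\eta(z)-\eta(w))^2 .
\]
Take $\eta=e^{\psi/16}$. Then $\mathcal D(\eta)=Q_{\psi/16}(\eta h)$. By \eqref{scale}, admissibility and \eqref{gst},
\[
\mathcal D(\eta)\le\frac1{256}\cE_\theta(\eta h)\le\frac12\cE_s(\eta h)=\frac12\big(\gamma+\mathcal D(\eta)\big).
\]
All terms are finite, so $\mathcal D(\eta)\le\gamma$.

The function $\zeta=(e^{k/16}-\eta)/(e^{k/16}-1)$ equals $1$ at $x$ and vanishes outside $D$. By \eqref{cap} and \eqref{gst},
\[
g^D_s(x,x)^{-1}\le\cE_s(\zeta h)=\gamma+\frac{\mathcal D(\eta)}{(e^{k/16}-1)^2}\le\gamma\big(1+4e^{-k/8}\big).
\]
This implies \eqref{agdiag}.
\end{proof}

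\begin{proof}[Proof of \eqref{UE}]
If $n\le3$, the estimate follows from $k(n,x,y)\le3$, $W(\cdot,n)\le4\mu$ and $p_j(x,y)\le(\mu(x)\mu(y))^{-1/2}$. Let $n\ge4$ and put $a_j=W_n(x,y)p_j(x,y)$. By Lemma \ref{l:diag},
\begin{equation}\label{aj}
a_j\le C_1,\qquad|a_{j+2}-a_j|\le C_1/n\qquad(j\ge n).
\end{equation}
It suffices to prove $a_n+a_{n+1}\le Ce^{-k/64}$ for any $k,\psi,D$ as in Definition \ref{d:k} with $k\ge128$.

Let $s=k/(128n)\ge1/n$. For $j\le3n$ we have $(1+s)^{j+1}\le e^{k/32}$. Lemma \ref{l:agmon} and \eqref{gW} therefore give
\[
\sum_{j=n}^{3n}\big(p_j(x,y)-p^D_j(x,y)\big)\le\frac{2ne^{-k/32}}{W_n(x,y)} .
\]
If $y\notin D$, then $p_j^D(x,y)=0$. Otherwise $\lambda(D)\ge k/n$, and $p^D_j(x,y)\le Ce^{-k/2}/W_n(x,y)$ by Lemma \ref{l:diag}. In both cases
\[
\sum_{j=n}^{3n}a_j\le Cne^{-k/32}.
\]
Let $j\in\{n,n+1\}$. By \eqref{aj}, $a_{j+2i}\ge a_j/2$ for $0\le i\le na_j/(2C_1)$, and these indices do not exceed $3n$. So the last sum is at least $na_j^2/(4C_1)$, and $a_j\le Ce^{-k/64}$.
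\end{proof}

\subsection{The lower estimate}

\begin{proof}[Proof of \eqref{LE}]
Put $\kappa=16^3(1+k(n,x,y))$. Assume first that $\kappa\le n$, and let $\theta=\kappa/n$. Lemmas \ref{l:ratio} and \ref{l:scale}, with $M=16$, give the following statement, because $\kappa/16^3>k(n,x,y)$.

\begin{quote}
$(*)$ Let $u,v>0$ satisfy $Pu\le(1+\theta)u$ and $Pv\le(1+\theta)v$, and let $\psi=\frac12\log(u/v)$. Then $D=\{\psi<\psi(x)+\kappa/16\}$ contains $y$, and $\lambda(D)<\kappa/(16n)$.
\end{quote}
Exchanging $u$ and $v$, we also get $|\psi(y)-\psi(x)|<\kappa/16$. We use $(*)$ twice.

\emph{Step 1: the walk reaches its target.} Take $u=g_\theta(\cdot,y)$ and $v=g_\theta(\cdot,x)$. By \eqref{hit} and $(*)$,
\[
\bE_x(1+\theta)^{-\tau_y}\;\bE_y(1+\theta)^{-\tau_x}=e^{-2(\psi(y)-\psi(x))}\ge e^{-\kappa/8}.
\]
The left side is an expectation for two independent walks. The event that either hitting time exceeds $n$ contributes at most $(1+\theta)^{-n}\le e^{-\kappa/2}$. Hence
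\begin{equation}\label{reach}
\bP_x(\tau_y\le n)\,\bP_y(\tau_x\le n)\ge e^{-\kappa/8}-e^{-\kappa/2}\ge e^{-\kappa}.
\end{equation}

\emph{Step 2: the diagonal estimate.} Let $w\in\{x,y\}$. Take $v=g_\theta(\cdot,w)$ and $u=P^{2n}v$. Both satisfy the hypothesis of $(*)$. Put $a=u(w)/v(w)$.

On the set $D$ of $(*)$ we have $\psi<\psi(w)+\kappa/8$. Thus
\[
(P^D)^{2n}v\le u\le ae^{\kappa/4}v\qquad\text{on }D .
\]
The Schur test and \eqref{norm} give
\[
ae^{\kappa/4}\ge(1-\lambda(D))^{2n}\ge\Big(1-\frac{\kappa}{16n}\Big)^{2n}\ge e^{-\kappa/4},
\]
so $a\ge e^{-\kappa}$. On the other hand, by \eqref{mono} and \eqref{gW},
\[
u(w)=\sum_{j\ge0}\frac{p_{2n+j}(w,w)}{(1+\theta)^{j+1}}\le\frac{p_{2n}(w,w)}\theta,
\qquad v(w)\ge\frac1{\theta W(w,n)} .
\]
Therefore
\begin{equation}\label{stay}
p_{2n}(w,w)\ge\frac{e^{-\kappa}}{W(w,n)}\qquad(w=x,y).
\end{equation}

\emph{Step 3: conclusion.} For $0\le l\le n$, one of $n-l$ and $n-l+1$ is even and at most $2n$. So $\tp_{n-l}(y,y)\ge p_{2n}(y,y)$ by \eqref{mono}. The strong Markov property at $\tau_y$ gives
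\[
\tp_n(x,y)\ge\bP_x(\tau_y\le n)\,p_{2n}(y,y).
\]
Multiply this by the same inequality with $x$ and $y$ exchanged. By \eqref{reach} and \eqref{stay},
\[
\tp_n(x,y)\ge\frac{e^{-3\kappa/2}}{W_n(x,y)} .
\]
This proves \eqref{LE} when $1+k(n,x,y)\le16^{-3}n$.

Finally assume $(p_0)$, $n\ge d(x,y)$ and $\kappa>n$. Following a geodesic and then moving back and forth along an edge, we find a path from $x$ to $y$ of length $j\in\{n,n+1\}$. Then
\[
W_n(x,y)p_j(x,y)\ge\sqrt{\bP_x(X_j=y)\bP_y(X_j=x)}\ge p_0^{n+1}\ge p_0^{2\kappa}.\qedhere
\]
\end{proof}

\section{Stability theory}\label{s:stab}

\subsection{Rough isometries}

\begin{proof}[Proof of Theorem \ref{t:RI}]
Constants in this proof depend on $a,b,p_0$. By $(p_0)$, a ball of bounded radius has boundedly many vertices, and all its edge and vertex weights are comparable. Choose $\Psi:\Gamma'\to\Gamma$ with $d'(\Phi\Psi z',z')\le b$. Then $\Psi$ is a rough isometry, $d(\Psi\Phi z,z)\le C$, and both maps have fibers of bounded size.

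We shall use only that $x'$ and $y'$ are at bounded distance from $\Phi x$ and $\Phi y$. This assumption is symmetric in the two graphs, so it is enough to prove one direction of each comparison.

\emph{Test functions.} Fix a sufficiently large constant $R$. To a finitely supported $f'\ge0$ on $\Gamma'$ associate
\[
f(z)=\max\{f'(z'):d'(z',\Phi z)\le R\}.
\]
For $z\sim w$, the difference $|f(z)-f(w)|$ is at most the oscillation of $f'$ on the ball $B'(\Phi z,R+a+b+1)$. So $\mu_{z,w}(f(z)-f(w))^2$ is bounded by a constant times the energy of $f'$ in that ball. These balls have bounded overlap. Consequently
\begin{equation}\label{transfer}
\cE(f)\le C\cE'(f'),\qquad\|f\|_\mu\simeq\|f'\|_{\mu'},\qquad f(x)\ge f'(x').
\end{equation}
Nonnegative finitely supported functions suffice in the definitions of $W$ and $\lambda$. Thus $W(x,n)\le CW'(x',n)$.

\emph{Admissible functions.} Let $\psi$ be $\theta$-admissible on $\Gamma$, with $\theta\le1$ and $\psi(x)=0$. Put $\psi'=\psi\circ\Psi-\psi(\Psi x')$. By Remark \ref{r:lip}, $\psi$ and $\psi'$ have bounded increments, and
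\begin{equation}\label{close}
|\psi'(z')-\psi(z)|\le C\qquad\text{if }d'(z',\Phi z)\le R .
\end{equation}
For each edge $z'w'$ of $\Gamma'$ choose a geodesic $\pi$ from $\Psi z'$ to $\Psi w'$. It has bounded length. For large $R$ we have $f\ge\max\{f'(z'),f'(w')\}$ on $\pi$. Since $\chi(s)\simeq s^2$ for bounded $s$,
\[
\mu'_{z',w'}\,\chi(\psi'(z')-\psi'(w'))f'(z')f'(w')
\le C\sum_{zw\in\pi}\mu_{z,w}\,\chi(\psi(z)-\psi(w))f(z)f(w).
\]
Each edge of $\Gamma$ lies on boundedly many of these geodesics. Summing and using \eqref{transfer}, we obtain for some constant $M\ge2$
\begin{equation}\label{Qtr}
Q'_{\psi'}(f')\le CQ_\psi(f)\le C\cE_\theta(f)\le M\cE'_\theta(f').
\end{equation}

\emph{The kernel function.} Let $k,\psi,D$ be as in Definition \ref{d:k}. We may assume that $k$ exceeds a large constant. Put $D'=\{\psi'<k/2\}$. By \eqref{close}, $y\notin D$ implies $y'\notin D'$. Also, if $f'$ is supported in $D'$, then $f$ is supported in $D$. Hence $\lambda'(D')\ge c\lambda(D)$ by \eqref{transfer}. Enlarging $M$ and applying Lemma \ref{l:scale} with \eqref{Qtr}, we get $k'(n,x',y')\ge k/M^3$. This proves statement 1.

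\emph{The heat kernel.} For $r_n=W_n\tp_n$, statement 2 follows from statement 1 and Theorem \ref{t:main}. The other normalization is obtained by multiplying by $\sqrt{\mu(x)\mu(y)}/W_n(x,y)$. This factor is at most $1$ and is comparable on the two graphs. Since we may take $c\le1\le C$, \eqref{holder} is preserved.

\emph{The Green distance.} For $0<\theta\le1$ put
\[
d_\theta(x,y)=\log\frac{\sqrt{g_\theta(x,x)g_\theta(y,y)}}{g_\theta(x,y)}\ge0 .
\]
Lemma \ref{l:ratio}, applied to $g_\theta(\cdot,y)$ and $g_\theta(\cdot,x)$, gives a $\theta$-admissible $\psi$ with $\psi(x)=0$ and $\psi(y)=d_\theta(x,y)$. By \eqref{Qtr} and \eqref{scale}, $\psi'/M$ is $\theta$-admissible on $\Gamma'$. By \eqref{close}, $\psi'(y')\ge d_\theta(x,y)-C$. If $\psi'(y')>0$, apply Lemma \ref{l:agmon} with $k=\psi'(y')/M$. In every case we obtain
\[
d'_{\theta/128}(x',y')\ge c\,d_\theta(x,y)-C .
\]
By \eqref{hit}, $d_\theta\to d_G$ as $\theta\downarrow0$. This proves statement 3.
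\end{proof}

\subsection{The exact comparison}

For finite $\Omega\subset\Gamma$ let $L^\Omega$, $H_t^\Omega$ and $N_t^\Omega$ correspond to Dirichlet conditions outside $\Omega$. As $\Omega\uparrow\Gamma$ the kernels increase to $h_t$, so $N_t^\Omega(A,B)\uparrow N_t(A,B)$.

Call a $C^1$ family $(\psi_s)_{0\le s\le t}$ of functions on $\Omega$ \emph{admissible} if for all $s$ and all $f\ge0$ supported in $\Omega$
\begin{equation}\label{padm}
Q_{\psi_s}(f)+\sum_{z\in\Omega}\partial_s\psi_s(z)f(z)^2m(z)\le\cE(f).
\end{equation}
Such families determine $N_t^\Omega$ exactly.

\begin{lemma}\label{l:dual}
Let $A,B\subset\Omega$. Then $N_t^\Omega(A,B)$ is the infimum of the numbers $N>0$ for which some admissible family satisfies
\begin{equation}\label{ends}
\psi_0\le\tfrac12\log N\ \text{ on }A,\qquad\psi_t\ge-\tfrac12\log N\ \text{ on }B .
\end{equation}
\end{lemma}

\begin{proof}
We omit the superscript $\Omega$. Suppose that an admissible family satisfies \eqref{ends}. Let $w\ge0$ be supported in $A$, and put $f_s=e^{\psi_s}H_sw$. Differentiating and using the symmetry of the weights,
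\[
\frac12\frac d{ds}\|f_s\|_m^2=\sum_z\partial_s\psi_s(z)f_s(z)^2m(z)+Q_{\psi_s}(f_s)-\cE(f_s)\le0 .
\]
Hence $N^{-1/2}\|1_BH_tw\|_m\le\|f_t\|_m\le\|f_0\|_m\le N^{1/2}\|w\|_m$. As the kernel is nonnegative, $N_t(A,B)\le N$.

Conversely, let $N>N_t(A,B)$. The operator $T(u,v)=(1_AH_tv,1_BH_tu)$ has nonnegative entries. It maps into $\ell^2(A,m)\oplus\ell^2(B,m)$, and on that space its norm is $N_t(A,B)$. So the series $\sum_{j\ge0}N^{-j}T^j(1,1)$ converges to a pair $u,v\ge1$ with
\[
u=1+N^{-1}1_AH_tv,\qquad v=1+N^{-1}1_BH_tu .
\]
The functions $u_s=H_su$ and $v_s=H_{t-s}v$ are positive on $\Omega$. The family $\psi_s=\frac12\log(v_s/u_s)$ satisfies \eqref{ends}, and
\[
\partial_s\psi_s=-\frac12\Big(\frac{Lu_s}{u_s}+\frac{Lv_s}{v_s}\Big).
\]
Since $mL=\mu\,(P^\Omega-I)$ on $\Omega$, inequality \eqref{ratio} is precisely \eqref{padm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
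Statement 1 follows by applying statement 2 to deterministic $\omega$ and then exchanging $\mu$ and $\mu'$. For statement 2 it suffices to work on a finite $\Omega$, with $A,B$ replaced by their intersections with $\Omega$.

Suppose first that the configuration $\omega$ takes finitely many values. For each value choose $N_\omega>N'_t(A,B)$. Lemma \ref{l:dual} gives a family $\psi^\omega$ which is admissible for $\omega\mu$ and satisfies \eqref{ends} with $N_\omega$. We claim that $\psi=\Lambda^{-1}\bE\psi^\omega$ is admissible for $\mu$.

Fix a time $s$ and an edge $e=zw$ in $\Omega$. Put $Y=\psi_s^\omega(z)-\psi_s^\omega(w)$ and $\sigma=\max\{1,\omega_e^{-1}\}$. By \eqref{scale},
\[
\omega_e\chi(Y)\ge\sigma^{-1}\chi(Y)\ge\sigma\chi(Y/\sigma).
\]
The function $(Y,\sigma)\mapsto\sigma\chi(Y/\sigma)$ is jointly convex, and nonincreasing in $\sigma$. By Jensen's inequality and $\bE\sigma\le\Lambda$,
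\[
\bE[\omega_e\chi(Y)]\ge\Lambda\chi(\bE Y/\Lambda)=\Lambda\chi(\psi_s(z)-\psi_s(w)).
\]
Moreover $\bE\,\cE'(f)\le\Lambda\cE(f)$. Taking expectations in \eqref{padm} for $\omega\mu$ and dividing by $\Lambda$ proves the claim.

The family $\psi$ satisfies \eqref{ends} with $\log N=\Lambda^{-1}\bE\log N_\omega$. By Lemma \ref{l:dual}, $\Lambda\log N_t(A,B)\le\bE\log N_\omega$. Now let $N_\omega\downarrow N'_t(A,B)$.

In the general case, replace $\omega$ by its conditional expectations along an increasing sequence of finite $\sigma$-fields which generates $\sigma(\omega)$. Both moment bounds are preserved, by Jensen's inequality. The finite matrices of the generators converge almost surely, by martingale convergence. Fatou's lemma applied to $-\log N'_t(A,B)\ge0$ completes the proof.
\end{proof}

\subsection{Graphs with regular volume and time}\label{s:regular}

We now show that \eqref{exact} gives the correct polynomial factor on regular graphs, including transient ones. Assume that $V(x,R)\simeq R^\alpha$ for $R\ge1$, and let $m=\mu$. Assume also that for some $\beta\ge2$ and all $t\ge1$,
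\begin{align}
h_t(x,y)&\le Ct^{-\alpha/\beta}\exp\big(-c\,d(x,y)/t^{1/\beta}\big),\label{S1}\\
h_t(x,y)&\ge ct^{-\alpha/\beta}\qquad\text{if }d(x,y)\le t^{1/\beta}.\label{S2}
\end{align}
These bounds hold on the graphs satisfying \eqref{SG}. Qualitatively, the next result is due to Barlow and Bass \cite{BB}. The proof below needs no Moser iteration and gives the dependence on $\Lambda$; compare \cite{BG} for the Euclidean Harnack inequality.

\begin{theorem}\label{t:BB}
Under these assumptions let $\Lambda\ge2$ and $\Lambda^{-1}\le\mu'_e/\mu_e\le\Lambda$. With constants independent of $\Lambda$ and $\mu'$,
\begin{align}
h'_t(x,y)&\le\Lambda^Ct^{-\alpha/\beta}\exp\Big(-\frac{c\,d(x,y)}{\Lambda t^{1/\beta}}\Big)
&&\text{for }t\ge2,\label{S3}\\
h'_t(x,y)&\ge\Lambda^{-C\Lambda}t^{-\alpha/\beta}
&&\text{for }t\ge\Lambda^C,\ d(x,y)\le\tfrac14t^{1/\beta}.\label{S4}
\end{align}
\end{theorem}

\begin{proof}
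Since $m\simeq1$, we have $h_t\le Ct^{-\alpha/\beta}$ for all $t>0$. By \cite[Theorem 2.1]{CKS}, this is equivalent to the Nash inequality
\[
\|f\|_2^{2+2\beta/\alpha}\le C\cE(f)\|f\|_1^{2\beta/\alpha}.
\]
The same inequality holds for $\Lambda\cE'\ge\cE$. Hence $h'_t\le C(\Lambda/t)^{\alpha/\beta}$.

The Schur test and \eqref{S1} give $N_t(A,B)\le C\exp(-c\,d(A,B)/t^{1/\beta})$ for $t\ge1$. By \eqref{exact},
\begin{equation}\label{DG}
N'_t(A,B)\le C\exp\Big(-\frac{c\,d(A,B)}{\Lambda t^{1/\beta}}\Big).
\end{equation}

\emph{The upper bound.} Let $I(t,r)$ be the $\ell^2(m)$ norm of $h'_t(x,\cdot)$ outside $B(x,r)$. Splitting $h'_t(x,\cdot)$ into its parts inside and outside this ball, we get
\[
I(2t,r+s)\le I(t,r)+\|h'_t(x,\cdot)\|_2\,N'_t\big(B(x,r),B(x,r+s)^c\big).
\]
For $t\ge1$ put $t_j=2^{-j}t$, and choose $J$ with $1\le t_J<2$. Put $s_j=c_1r2^{-j/(2\beta)}$, with $c_1$ so small that $s_J+\sum_{j=1}^Js_j\le r$. Bound $I(t_J,s_J)$ by \eqref{DG} with $A=\{x\}$, and iterate the last inequality with increments $s_J,\dots,s_1$. If $\rho=r/(\Lambda t^{1/\beta})\ge1$, this yields
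\[
I(t,r)\le\Lambda^Ct^{-\alpha/(2\beta)}\sum_{j\ge0}2^{j\alpha/(2\beta)}e^{-c\rho2^{j/(2\beta)}}
\le\Lambda^Ct^{-\alpha/(2\beta)}e^{-c\rho}.
\]
For $\rho<1$ the final bound follows from the diagonal estimate. Every vertex is at distance at least $d(x,y)/2$ from $x$ or from $y$. So \eqref{S3} follows from the semigroup property and the Cauchy--Schwarz inequality.

\emph{The lower bound.} Let $R=t^{1/\beta}/8$ and $s=\Lambda^{-C_1}t\ge2$. If $C_1\ge2$ is large enough, \eqref{S3} shows that $h'_s(x,\cdot)$ has mass at most $1/2$ outside $B(x,R)$. Its total mass is $1$, as the jump rates are bounded. Therefore it has mass at least $1/4$ on
\[
A_x=\{z\in B(x,R):h'_s(x,z)\ge1/(4V(x,R))\}.
\]
By the diagonal estimate, $m(A_x)\ge\Lambda^{-C}t^{\alpha/\beta}$. The same holds for $A_y$.

Let $T=t-2s\ge t/2$. The bound \eqref{S2} at time $T$ applies on $A_x\times A_y$. Testing on indicators gives $N_T(A_x,A_y)\ge\Lambda^{-C}$, and so $N'_T(A_x,A_y)\ge\Lambda^{-C\Lambda}$ by \eqref{exact}. The operator norm is at most the Hilbert--Schmidt norm, whence
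\[
\sum_{z\in A_x,\,w\in A_y}h'_T(z,w)m(z)m(w)\ge\frac{N'_T(A_x,A_y)^2}{\sup h'_T}\ge\Lambda^{-C\Lambda}t^{\alpha/\beta}.
\]
Inserting this into $H'_t=H'_sH'_TH'_s$ proves \eqref{S4}.
\end{proof}

The factor $\Lambda^{-C\Lambda}=e^{-C\Lambda\log\Lambda}$ is optimal up to the logarithm, as the weights $\mu'=\mu/\Lambda$ on $\Z$ show.

\section{Examples}\label{s:ex}

\subsection{Sub-Gaussian graphs}

Assume $(p_0)$, $V(x,R)\simeq R^\alpha$ and \eqref{SG}. By \eqref{cap}, $W(x,n)=n/g_{1/n}(x,x)$, which can be computed by summing \eqref{SG} on the diagonal. Comparison with Theorem \ref{t:main} then identifies $k$. With $K=(d(x,y)^\beta/n)^{1/(\beta-1)}$ and $n\ge\max\{3,d(x,y)\}$, the values up to bounded factors are
\[
\begin{array}{c|c|c}
 & W(x,n) & 1+k(n,x,y)\\ \hline
\alpha<\beta & n^{\alpha/\beta} & 1+K\\
\alpha=\beta & n/\log n & \log\log n+K\\
\alpha>\beta & n & \log n+K
\end{array}
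\]

\subsection{Graphs roughly isometric to the lamplighter group}

On $\Z_2\wr\Z$ consider the walk which randomizes the current lamp, moves by $\pm1$, and randomizes the new lamp. Its return probability at even times $n$ lies between $ce^{-Cn^{1/3}}$ and $Ce^{-cn^{1/3}}$ \cite{PS2}.

Given the path of the lamplighter, the visited lamps are independent and uniform. To go from $x$ to $y$ he must visit at least $c\,d(x,y)$ lamps. Thus $p_n(x,y)\le Ce^{-c\,d(x,y)}$. Following a geodesic gives $\tp_n(x,y)\ge8^{-d(x,y)}\tp_{n-d(x,y)}(y,y)$. Together these yield
\[
ce^{-C(n^{1/3}+d(x,y))}\le\tp_n(x,y)\le Ce^{-c(n^{1/3}+d(x,y))}\qquad\text{for }n\ge C(1+d(x,y)).
\]
By Theorem \ref{t:RI}, the same estimate holds for the simple random walk on every graph of bounded degree which is roughly isometric to this group. Such a graph need have no symmetry, and the independence of the lamps is lost. Nash inequalities and the Carne--Varopoulos bound give only the exponent $n^{1/3}+d(x,y)^2/n$ in the upper estimate.

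\subsection{The powers are necessary}\label{s:unstable}

Take a ray $o=x_0,x_1,\dots$. At each $x_j$ attach an infinite binary tree with root $x_j$, and a path of length $2^j$. Let $\mu_e=1$ on all edges. Let $\mu'_e=\eta=2^{-32}$ on the edges of the ray and $\mu'_e=1$ elsewhere.

For $\mu$, take $j=\lceil\log_2n\rceil$ with $n$ large. The walk can go straight to $x_j$, make one excursion of length $2(n-j)$ into the attached path, and come straight back. The degrees are at most $5$, so
\[
p_{2n}(o,o)\ge c\,25^{-j}n^{-3/2}\ge cn^{-7}.
\]

For $\mu'$, at each visit to $x_i$ the walk steps to $x_{i+1}$ with probability $\eta/\mu'(x_i)$. It leaves for ever through the tree with probability $1/\mu'(x_i)$. So it reaches $x_j$ with probability at most $\eta^j$.

Take $j=\lfloor\frac14\log_2n\rfloor$, and let $D$ be the component of $o$ in $\Gamma\setminus\{x_j\}$. On each binary tree, including its root, $\sum f^2$ is bounded by a constant times the energy there. On the path at $x_i$, $\sum f^2$ is bounded by $C2^if(x_i)^2$ plus $C4^i$ times the energy of the path. Hence $\lambda'(D)\ge c4^{-j}\ge cn^{-1/2}$, and
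\[
p'_{2n}(o,o)\le\eta^j+e^{-c\sqrt n}\le Cn^{-8}.
\]
So \eqref{holder} cannot be improved to a comparison up to constants, even on the diagonal and even if time is rescaled.

Finally, take $\Z^2$ with unit weights and $m=1$. Let $\mu'$ equal $\Lambda^{-1}$ on horizontal edges and $\Lambda$ on vertical edges. Let $d\to\infty$ and $t=d^{3/2}$. For two points at distance $d$ on a coordinate axis, the local moderate deviation asymptotics give $-\log N_t\sim d^2/(4t)$. For $\mu'$ they give $\Lambda d^2/(4t)$ in the horizontal direction and $d^2/(4\Lambda t)$ in the vertical direction. Both exponents in \eqref{exact} are therefore optimal.

\section{List of the main conditions}

\[
\begin{array}{lll}
\text{symbol} & \text{equation} & \text{name}\\[2pt]
(p_0) & \eqref{p0} & \text{controlled weights}\\
W(x,n) & \eqref{W} & \text{effective volume}\\
\psi & \eqref{adm} & \theta\text{-admissible function}\\
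k(n,x,y) & \eqref{alt} & \text{kernel function}\\
\Phi & \eqref{RI} & \text{rough isometry}\\
(\psi_s) & \eqref{padm} & \text{admissible family}
\end{array}
\]

\end{document}
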